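\documentclass{amsart}

\usepackage{amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\otp}{otp}

\newcommand{\seq}[2]{\langle #1 : #2 \rangle}
\newcommand{\Col}{\textup{Col}}
\newcommand{\GCH}{\textup{\textsf{GCH}}}
\newcommand{\ZFC}{\textup{\textsf{ZFC}}}
\newcommand{\Dict}{\textup{\textsf{D}}}
\newcommand{\App}{\textup{\textsf{A}}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\cat}{{}^\frown}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
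\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}

\title{On Collapsing Cardinals without Cardinal Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Abraham and Asper{\'o} showed in $\ZFC$ that $\aleph_2$ and $\aleph_3$, respectively, can be collapsed while all other cardinals are preserved. We first obtain this for every uncountable $\aleph_n$ from a weak form of approachability. Then, assuming only that $0^\#$ does not exist, we obtain it for the successor of every regular cardinal, and we determine exactly which sets of cardinals a forcing can collapse. Nothing is assumed about the continuum function.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a model of set theory is which sets of its cardinals can be collapsed by forcing. Under $\GCH$, the L{\'e}vy collapses give precise control. Without $\GCH$ they overshoot, because $\Col(\kappa,\kappa^+)$ collapses every cardinal in the interval $(\kappa,2^{<\kappa}]$. Bukovsk{\'y} and Copl{\'a}kov{\'a}-Hartov{\'a} \cite{BCH} and Levine \cite{Levine} studied how this kind of control interacts with minimality, and their tree forcings depend on cardinal arithmetic as well. For example, Levine's minimal collapse of $\aleph_2$ preserves $\aleph_3$ because each condition has only $\aleph_2^{\aleph_0}=\aleph_2$ nodes.

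In 1983, Abraham \cite{Abraham} proved in $\ZFC$ that some forcing collapses $\aleph_2$ and no other cardinal, and he asked about $\aleph_3$. Todor{\v c}evi{\'c} showed that any $\aleph_n$ can be collapsed to $\aleph_1$ with no further damage (see the introduction of \cite{Aspero}). Abraham's question was answered positively by Asper{\'o} in 2018 \cite{Aspero}. As far as we know, the problem has remained open from $\aleph_4$ onward.

We will solve the general problem for all models in which $0^\#$ does not exist. In such a model, for every regular $\kappa$ there is a forcing that collapses $\kappa^+$ and nothing else. In fact, Theorem~\ref{patterns} characterizes the classes that can be forced to be the class of all cardinals. The only obstructions are those coming from weak covering and from a lemma of Shelah, and the continuum function plays no role. Below $\aleph_\omega$ we can allow large cardinals. Theorem~\ref{finite} shows that $\aleph_{n+1}$ can be collapsed by itself provided that, for $3\le k\le n$, the approachability ideal $I[\omega_k]$ contains some stationary set of ordinals of cofinality $\omega_{k-1}$. The hypothesis is vacuous for $n\le 2$, so this includes the theorems of Abraham and Asper{\'o}.

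The overall strategy is Abraham's: prepare the universe so that a thin collapse, too small to harm the larger cardinals, becomes distributive. He did this with Cohen reals. We isolate what is needed in the notion of a \emph{dictionary}, which is a small family of words that is nonmeager at every regular length. The difficulty is to pass from a dictionary on $\theta$ to one on $\theta^+$, since the usual way of adding $\theta^+$ generic words collapses $2^{<\theta}$. Our forcing uses elementary submodels as side conditions in the manner of Mitchell \cite{Mitchell} and Neeman \cite{Neeman}. The new point is that, below its side conditions, a condition can be extended only by running a program written in the old dictionary. Each side condition can run the same program internally, and this lets us take limits although the models are not even countably closed. Ordering conditions by the way they are built is reminiscent of the historic forcing of Baumgartner and Shelah \cite{BS}.

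The characterization in Theorem~\ref{patterns} needs some restriction on large cardinals, since Woodin's stationary tower can collapse $\aleph_{\omega+1}$ and preserve $\aleph_\omega$ (see \cite{AAK}). We do not know whether any hypothesis is needed to collapse a single successor of a regular cardinal. Our results show that a counterexample at $\aleph_4$ would have to contain $0^\#$ and also exhibit at $\omega_3$ the total failure of approachability that Mitchell obtained at $\omega_2$ \cite{Mitchell}.

\subsection{Definitions and Notation}
Our background reference is \cite{Jech}. Cardinals are infinite, and $q\le p$ means that $q$ is stronger than $p$. A poset is \emph{${<}\kappa$-distributive} if any intersection of fewer than $\kappa$ dense open sets is dense. We use $\chi$ and $\chi'$ for sufficiently large regular cardinals with $H(\chi)\in H(\chi')$, and we fix a well-order $<_\chi$ of $H(\chi)$.

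\begin{definition}
A \emph{word} over $X$ is a function $w$ from an ordinal $\lh(w)$ into $X$. Its values are its \emph{letters}.
\begin{enumerate}
\item If $v=u\cat t$, then we write $u\sqsubseteq v$, and we call $u$ an initial segment and $t$ a final segment of $v$.
\item If the letters of $w$ are ordinals, then $w^0,w^1$ are the words such that $w(\xi)$ is the G{\"o}del code of $(w^0(\xi),w^1(\xi))$.
\item Let $\sigma$ be regular. A word $w\in{}^\sigma\lambda$ \emph{follows} $F\colon{}^{<\sigma}\lambda\to\lambda$ if $w(\xi)=F(w\rest\xi)$ for unboundedly many $\xi<\sigma$.
\item A class is \emph{$(\sigma,\lambda)$-Baire} if every such $F$ is followed by one of its members.
\item An inner model is \emph{$\sigma$-Baire} if it is $(\sigma,\lambda)$-Baire for all $\lambda>0$.
\end{enumerate}
\end{definition}

In (5) it is enough to consider arbitrarily large $\lambda$, since large letters can be replaced by $0$.

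\begin{definition}
Let $\theta$ be regular and let $\vec a=\seq{a_\beta}{\beta<\theta^+}$. A limit ordinal $\delta<\theta^+$ is \emph{approachable} with respect to $\vec a$ if it has a cofinal subset of order type $\cf(\delta)$ whose proper initial segments all lie in $\{a_\beta:\beta<\delta\}$. We write $\App(\theta^+)$ if, for some $\vec a$, stationarily many $\delta<\theta^+$ of cofinality $\theta$ are approachable.
\end{definition}

The principle $\App(\theta^+)$ follows from $2^{<\theta}\le\theta^+$ and also from $\square^*_\theta$. For smaller cofinalities no assumption is needed.

\begin{fact}[Shelah {\cite[Theorem 4.4]{Sh351}}]\label{smallcof}
If $\theta$ is regular, then there are $\vec a$ and a club in $\theta^+$ all of whose points of cofinality less than $\theta$ are approachable with respect to $\vec a$.
\end{fact}

\begin{definition}
A \emph{$\theta$-chain} is a continuous increasing sequence $\vec M=\seq{M_\gamma}{\gamma<\theta^+}$ of elementary submodels of $(H(\chi),\in,<_\chi)$ of size $\theta$ such that $\theta+1\subseteq M_0$ and $\vec M\rest(\gamma+1)\in M_{\gamma+1}$. We write $M$ for its union.
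\end{definition}

Suppose that $N\prec H(\chi')$ has size $\theta$, that $\theta\subseteq N$ and $\vec M\in N$, and that $\delta=N\cap\theta^+$. Then $N\cap M=M_\delta$ and $M_\delta\cap\theta^+=\delta$. We will use this without comment.

If $0^\#$ does not exist, then it does not exist in any inner model of any set-generic extension, so the next fact applies in all such models.

\begin{fact}\label{covering}
Assume that $0^\#$ does not exist.
\begin{enumerate}
\item \textup{(Jensen, see \cite{MitchellHB})} Every set of ordinals $x$ is contained in a constructible set of size at most $|x|+\aleph_1$. Hence $(\mu^+)^L=\mu^+$ and $\square_\mu$ hold for all singular cardinals $\mu$.
\item \textup{(Magidor \cite{Magidor})} Every set of ordinals that is closed under the primitive recursive set functions is a countable union of constructible sets.
\end{enumerate}
\end{fact}

\begin{fact}[Shelah {\cite[Chapter VII]{CA}}, see also \cite{Cummings}]\label{shelah}
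Let $U$ be an inner model of $\ZFC$ in which $\nu$ is a cardinal and $\square_\nu$ holds. If $(\nu^+)^U$ is a cardinal, then $\cf(\nu)=\cf(|\nu|)$.
\end{fact}

We need the following form of the strong covering lemma, which is due to Carlson and Shelah (see \cite{MitchellHB,CA}). We include a derivation.

\begin{lemma}\label{strong}
Assume that $0^\#$ does not exist. Let $N\prec H(\chi)$ have uncountable size $\kappa$, with $\kappa+1\subseteq N$. If every countable subset of $N$ is contained in an element of $N$ of size at most $\kappa$, then $N\cap\chi\in L$.
\end{lemma}

\begin{proof}
Write $X=N\cap\chi$ as a union of constructible sets $Z_n$. Let $x_\eta$ be the $\eta$th constructible set, and let $Y_n\in L$ be the union of those $x_\eta$ with $\eta\in Z_n$ that are sets of ordinals of order type less than $\kappa^+$. These $x_\eta$ are elements of $N$ of size at most $\kappa$, so $Y_n\subseteq X$. By Jensen covering and elementarity, every countable subset of $X$ is contained in some $Y_n$. Thus we cannot choose a point from each $X\setminus Y_n$, so $X=Y_n$ for some $n$.
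\end{proof}

\section{Results}

\subsection{Collapsing with a Dictionary}
We begin with our substitute for the assumption $\lambda^{<\kappa}=\lambda$.

\begin{definition}
Let $\kappa\le\lambda$ be cardinals with $\kappa$ regular. A \emph{$(\kappa,\lambda)$-dictionary} is a nonempty set $\W\subseteq{}^{<\kappa}\lambda$ such that:
\begin{enumerate}
\item $\W$ is closed under taking initial and final segments, appending a letter, and the maps $w\mapsto w^0$ and $w\mapsto w^1$;
\item $\W$ is $(\sigma,\lambda)$-Baire for every regular $\sigma<\kappa$.
\end{enumerate}
We write $\Dict(\kappa,\lambda)$ if there is a $(\kappa,\lambda)$-dictionary of size $\lambda$.
\end{definition}

Any family of size $\lambda$ that satisfies (2) can be closed off to witness $\Dict(\kappa,\lambda)$. In (2), only the values of $F$ on $\W$ matter.

\begin{definition}\label{Wclosed}
Let $\W$ be a $(\kappa,\lambda)$-dictionary. A poset $\P$ is \emph{$\W$-closed} if for every $p\in\P$ and every family $\D$ of at most $|\W|$ dense open sets, there are conditions $\seq{p_u}{u\in\W}$ such that:
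\begin{enumerate}[(a)]
\item $u\sqsubseteq v$ implies $p_v\le p_u\le p$;
\item for all $u\in\W$ and $D\in\D$ there is some $x<\lambda$ with $p_{u\cat\langle x\rangle}\in D$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{distributive}
If $\W$ is a $(\kappa,\lambda)$-dictionary and $\P$ is $\W$-closed, then $\P$ is ${<}\kappa$-distributive and forces that $\W$ is still $(\sigma,\lambda)$-Baire for all regular $\sigma<\kappa$.
\end{proposition}

\begin{proof}
If distributivity fails, take a counterexample of least size. We get a regular $\sigma<\kappa$, a decreasing sequence $\seq{D_\xi}{\xi<\sigma}$ of dense open sets, and a condition $p$ with no extension in their intersection. Fix conditions $p_u$ for this family. For $u\in\W$ of length less than $\sigma$, choose $F(u)$ so that $p_{u\cat\langle F(u)\rangle}\in D_{\lh(u)}$. If $w\in\W$ follows $F$, then $p_w$ lies in every $D_\xi$, a contradiction.

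Now suppose that $p$ forces $\dot F\colon{}^{<\sigma}\lambda\to\lambda$. Fix conditions $p_u$ for the dense sets that decide $\dot F(v)$, where $v\in\W$ and $\lh(v)<\sigma$. For $u\in\W$ of length less than $\sigma$, let $F(u)$ code a pair $(x,y)$ such that $p_{u^0\cat\langle x\rangle}\Vdash\dot F(u^1)=y$. If $w\in\W$ follows $F$, then $p_{w^0}$ forces that $w^1$ follows $\dot F$.
\end{proof}

\begin{proposition}\label{collapse}
If $\kappa<\lambda$ are regular and $\Dict(\kappa,\lambda)$ holds, then there is a ${<}\kappa$-distributive poset of size $\lambda$ that forces $|\lambda|=\kappa$. It collapses exactly the cardinals in $(\kappa,\lambda]$.
\end{proposition}

\begin{proof}
Let $\W$ witness $\Dict(\kappa,\lambda)$. Since $\lambda$ is regular, we can list $\W$ with repetitions as $\seq{w_\iota}{\iota<\lambda\text{ even}}$ so that $\range(w_\iota)\subseteq\iota$. Define words $t_\iota\in{}^{<\kappa}\lambda$ recursively, writing $t[u]$ for the concatenation of $\seq{t_{u(\xi)}}{\xi<\lh(u)}$: let $t_{2\beta+1}=\langle\beta\rangle$, and let $t_\iota=t[w_\iota]$ for even $\iota$.

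The set $T=\{t_\iota:\iota<\lambda\}$ contains $t[u]$ for all $u\in\W$, so in particular it is closed under finite concatenation. Let $q\le p$ if $q=p\cat t$ for some $t\in T$. The conditions $p_u=p\cat t[u]$ show that $T$ is $\W$-closed, where (a) uses closure of $\W$ under final segments. The union of a generic filter is a word of length at most $\kappa$ with range $\lambda$.
\end{proof}

The alphabet of a dictionary can be enlarged in $\ZFC$.

\begin{proposition}\label{stepup}
If $\kappa\le\theta$ are regular, then $\Dict(\kappa,\theta)$ implies $\Dict(\kappa,\theta^+)$.
\end{proposition}

\begin{proof}
Let $\W$ witness $\Dict(\kappa,\theta)$ and fix a regular $\sigma<\kappa$. It suffices to find a $(\sigma,\theta^+)$-Baire family of size $\theta^+$. By Fact~\ref{smallcof}, fix $\vec a$ and a stationary set $S$ of approachable points of cofinality $\sigma$, with witnesses $c_\delta$ for $\delta\in S$. For a club $E\subseteq\theta^+$, let $c_\delta^E$ be the function $\alpha\mapsto\sup(E\cap\alpha)$ on $c_\delta$.

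Shelah's club guessing argument gives a club $E^*$ such that every club $E\subseteq E^*$ has a limit point $\delta\in S$ with $c_\delta^E=c_\delta^{E^*}$. Indeed, otherwise we can build a decreasing sequence of clubs $\seq{E_\zeta}{\zeta<\sigma^+}$ in which each $E_{\zeta+1}$ is a counterexample for $E_\zeta$. If $\delta\in S$ is a limit point of their intersection, then the functions $c_\delta^{E_\zeta}$ are pointwise nonincreasing in $\zeta$. They are therefore eventually constant, a contradiction.

Fix a $\theta$-chain with $\W,\vec a,E^*\in M_0$. If $\delta\in S$ is a limit point of $E^*$, then $d_\delta=\range(c_\delta^{E^*})\setminus\{0\}$ is cofinal in $\delta$ and its proper initial segments are in $M_\delta$. For $\xi<\sigma$, let $\beta_\xi$ be the least $\beta\in d_\delta$ above all previous $\beta_\zeta$ such that $\seq{\beta_\zeta}{\zeta<\xi}\in M_\beta$. Such a $\beta$ exists because this sequence is definable from $\xi$, $d_\delta\cap\gamma$, and $\vec M\rest\gamma$ for some $\gamma<\delta$. Let $h_\beta$ be the $<_\chi$-least surjection from $\theta$ onto $\beta$. For $u\in\W$ of length at most $\sigma$, put
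\[
\pi_\delta(u)=\seq{h_{\beta_\xi}(u(\xi))}{\xi<\lh(u)}.
\]
If $\lh(u)=\xi<\sigma$, then $\pi_\delta(u)\in M_{\beta_\xi}$.

Given $F\colon{}^{<\sigma}\theta^+\to\theta^+$, let $E\subseteq E^*$ be a club of points $\beta$ such that $F[M_\beta]\subseteq\beta$. Choose $\delta$ as above, so that $d_\delta\subseteq E$. For $u\in\W$ of length $\xi<\sigma$ we have $F(\pi_\delta(u))<\beta_\xi$, so we can choose $F'(u)<\theta$ with $h_{\beta_\xi}(F'(u))=F(\pi_\delta(u))$. If $w\in\W$ follows $F'$, then $\pi_\delta(w)$ follows $F$.
\end{proof}

\subsection{A Dictionary on $\aleph_2$}
To increase the length of the words we have to force. The first step needs no hypotheses.

\begin{lemma}\label{firststep}
There is a cofinality-preserving forcing, consisting of a ccc poset followed by a poset of size $\aleph_2$, that forces $\Dict(\omega_1,\omega_1)$ and $\Dict(\omega_2,\omega_2)$. If $0^\#$ does not exist, then it also adds a set $A\subseteq\omega_2$ such that $L[A]$ is $\omega$-Baire and $\omega_1$-Baire.
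\end{lemma}

\begin{proof}
After a finite support iteration of Hechler forcing of length $\omega_1$, we may assume that the meager ideal has cofinality $\aleph_1$ (see \cite{BJ}). We use this in the following form:
\begin{itemize}
\item[$(\dagger)$] For every countable poset $a$ there are countable families $\D_i$ of dense sets, for $i<\omega_1$, such that for every countable family $\D$ of dense sets there is an $i$ for which all $\D_i$-generic filters are $\D$-generic.
\end{itemize}
To see this, consider the Polish space of filters that contain, for each $r\in a$, either $r$ or a condition incompatible with $r$. A subset of this space is comeager exactly when it contains all $\D$-generic filters for some countable $\D$.

Call a set of filters on $a$ \emph{large} if, for every $r\in a$ and every countable family $\D$ of dense sets, it has a $\D$-generic member containing $r$. A \emph{good tree} is a nonempty set $T\subseteq{}^{<\omega_1}\omega_1$ of size at most $\aleph_1$, closed under initial segments and ordered by reverse inclusion, such that for club many countable $a\subseteq T$ the filters on $a$ with union in $T$ form a large set. For example, $\{\emptyset\}$ is good.

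Fix a nonmeager $Z\subseteq{}^\omega\omega$ of size $\aleph_1$. Fix $A_0\subseteq\omega_2$ such that $L[A_0]$ contains $Z$ and computes $\omega_1$ and $\omega_2$ correctly. Let $\vec M$ be an $\omega_1$-chain with $Z,A_0\in M_0$, so that $L_{\omega_2}[A_0]\subseteq M$. Let $S$ be the set of $\delta<\omega_2$ of cofinality $\omega_1$ such that $M_\delta\cap\omega_2=\delta$ and club many countable subsets of $M_\delta$ are elements of $M_\delta$.

A \emph{precondition} is a countable partial function $p$ on $S$ such that for all $\delta\in\dom(p)$:
\begin{enumerate}
\item $p(\delta)=(T,t)$, where $T$ is a good tree and $t\in T$;
\item $p\rest\delta\in M_\delta$.
\end{enumerate}
The elements of $\dom(p)$ are the \emph{marks} of $p$. Let $\P$ be the set of preconditions in $M$. We extend a condition by adding marks and lengthening the nodes $t$, keeping the trees fixed. If $\delta$ is a mark of $q\in\P$ and $r\in\P\cap M_\delta$, then $r\cup q\rest[\delta,\omega_2)\in\P$.

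Call $N$ \emph{suitable} if it is the union of a continuous $\in$-chain $\seq{N_i}{i<\omega_1}$ of countable elementary submodels of $H(\chi')$ with $\vec M,\P,A_0\in N_0$. Then $\delta=N\cap\omega_2$ is in $S$. Indeed, $M_\delta$ has a filtration in $M$, and it agrees with $\seq{N_i\cap M}{i<\omega_1}$ on a club, where its members lie in $N\cap M=M_\delta$. Furthermore:
\begin{itemize}
\item[$(*)$] If $\delta$ is a mark of $q$ and $D\in N$ is dense, then there is some $q'\le q$ that agrees with $q$ from $\delta$ on and satisfies $q'\rest\delta\in D\cap N$.
\end{itemize}
Any $p\in\P\cap N$ can be given the mark $\delta$, so $\P$ preserves $\omega_2$.

For distributivity we imitate the proof of the iteration theorem for proper forcing. Let $J\prec H(\chi')$ be countable with $\vec M,\P\in J$. For $\gamma\le\delta$ in $J$ with $\delta\in S$, let $a(\gamma,\delta)$ be the set of $p\in\P\cap J\cap M_\delta$ with $\dom(p)\subseteq[\gamma,\delta)$. Unions of filters are taken coordinatewise.

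\begin{claim}
The filters on $a(\gamma,\delta)$ with union in $\P\cap M_\delta$ form a large set.
\end{claim}

\begin{proof}
We use induction on $\delta$. Let $a=a(\gamma,\delta)$ and $\beta=\sup(J\cap\delta)<\delta$. Being a precondition with domain contained in $\beta$ is definable from $\vec M\rest\beta$, and $J\cap M_\delta\in M_\delta$ because $\delta\in J\cap S$. So $a\in M_\delta$. Let $r\in a$ and a countable family $\D=\{D_n:n<\omega\}$ of dense sets be given. By $(\dagger)$ we may assume that $\D\in M_\delta$. By elementarity of $M_\delta$, it is then enough to find in $V$ a $\D$-generic filter that contains $r$ and whose union is a precondition.

Fix a countable $Q\prec H(\chi')$ containing everything mentioned so far. For any $\epsilon$ that is a mark of an element of $a$, the elements of $a$ with the mark $\epsilon$ form the product of $a(\gamma,\epsilon)$ with the elements whose least mark is $\epsilon$. Recall also that if $g$ is $Q$-generic for one factor of a product, then $g\times k$ is $Q$-generic as soon as $k$ meets a certain countable family of dense sets.

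We try to construct a decreasing sequence of conditions $r_n\le r$ in $a$, increasing marks $\epsilon_n\in\dom(r_n)$, and $Q$-generic filters $g_n$ on $a(\gamma,\epsilon_n)$ that contain $r_n\rest\epsilon_n$ and have union in $\P\cap M_{\epsilon_n}$. If $a=\{\emptyset\}$ there is nothing to prove. Otherwise take any nonempty $r_0\le r$ and any mark $\epsilon_0$ of $r_0$, and get $g_0$ from the inductive hypothesis. At stage $n$ there are two cases.

Suppose that no extension of $r_n$ in $a$ has a mark above $\epsilon_n$, and let $r_n(\epsilon_n)=(T,t)$. Below $r_n$, the poset $a$ is the product of $a(\gamma,\epsilon_n)$ and $T\cap J$. Since $T\in J$ is good, there is a filter $k$ on $T\cap J$ containing $t$ such that $\bigcup k\in T$ and $g_n\times k$ is $Q$-generic. Then $g_n\times k$ generates the desired filter and we stop.

Otherwise, the product decomposition and the genericity of $g_n$ give some $r_{n+1}\le r_n$ in $D_n$ that has a mark above $\epsilon_n$ and satisfies $r_{n+1}\rest\epsilon_n\in g_n$. Choose a mark $\epsilon_{n+1}>\epsilon_n$ of $r_{n+1}$, with bookkeeping to ensure that each mark of each $r_m$ is eventually surpassed. By the inductive hypothesis there is a filter $k$ on $a(\epsilon_n,\epsilon_{n+1})$ that contains $r_{n+1}\rest[\epsilon_n,\epsilon_{n+1})$, has union in $\P\cap M_{\epsilon_{n+1}}$, and makes $g_n\times k$ $Q$-generic. Let $g_{n+1}$ be the filter on $a(\gamma,\epsilon_{n+1})$ generated by $g_n\times k$.

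If we never stop, then the conditions $x\cup r_n\rest[\epsilon_n,\delta)$ with $x\in g_n$ generate a filter that contains every $r_n$. The restriction of its union to $\epsilon_n$ is the union of $g_n$, and each of its marks is below some $\epsilon_n$. So this union is a precondition.
\end{proof}

Given $p\in\P$ and dense open sets $D_n$, choose a suitable $N$ containing them, and then choose $J$ containing them and $\delta=N\cap\omega_2$. Each $D_n\cap a(0,\delta)$ is dense in $a(0,\delta)$, so the claim gives an extension of $p$ in $\bigcap_nD_n$. Thus $\P$ is ${<}\omega_1$-distributive. As $|\P|=\aleph_2$, it preserves all cofinalities. Let $c_\delta$ be the union of the nodes that the generic filter places at the mark $\delta$.

\begin{claim}
Suppose that $\lambda=\omega_2$, or that $\lambda\ge\omega_2$ and $0^\#$ does not exist. Then in the extension every $F\colon{}^{<\omega_1}\lambda\to\lambda$ is followed by a word $\pi\circ c_\delta$, where $\pi\in L[A_0]$ maps $\omega_1$ into $\lambda$.
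\end{claim}

\begin{proof}
Let $p\in\P$ and a name $\dot F$ be given. Take a suitable $N$ containing $p$, $\dot F$, and $U^*=L[A_0]\cap{}^{<\omega_1}\lambda$. Let $\delta=N\cap\omega_2$ and $U=N\cap U^*$. Then $U\in L[A_0]$. If $\lambda=\omega_2$, this is because $U=U^*\cap L_\delta[A_0]$. In the other case, the ordinals of $N$ form a constructible set by Lemma~\ref{strong}, and $U^*$ has an enumeration in $N\cap L[A_0]$.

Choose a bijection $\pi\colon\omega_1\to N\cap\lambda$ in $L[A_0]$, and let $T=\{t:\pi\circ t\in U\}$. Then $T\in L_{\omega_2}[A_0]\subseteq M$. We check that $T$ is good by working with its copy $U$. Since $U$ has a filtration in $L[A_0]$, for club many $i$ the set $a=N_i\cap U^*$ lies in $N\cap L[A_0]$. Take a surjection $f\colon\omega\to a$ in $N\cap L[A_0]$. Given $r\in a$ and $z\in{}^\omega\omega$, let $r_0=r$, and let $r_{n+1}$ be $f(z(n))$ if this extends $r_n$ and $r_n$ otherwise. For any countable $\D$, comeagerly many $z$ yield a $\D$-generic filter, so some $z\in Z$ does. Since $Z\subseteq N\cap L[A_0]$, the union of this filter is in $U$.

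Now consider any $q\le p\cup\{(\delta,(T,\emptyset))\}$. We can lengthen its node $t$ at $\delta$ beyond any given countable ordinal. As $\pi\circ t\in N$, we can use $(*)$ to decide $\dot F(\pi\circ t)$ to be some $\beta\in N$ without changing $t$, and then we can append $\pi^{-1}(\beta)$ to $t$. By density, $\pi\circ c_\delta$ is forced to follow $\dot F$.
\end{proof}

Work in the extension, and let $A\subseteq\omega_2$ code $A_0$ and the sequence of the $c_\delta$. The last claim takes care of words of length $\omega_1$. No reals were added, so $Z$ is still nonmeager. Suppose that a countable set $Y\ne\emptyset$ is closed under $F\colon{}^{<\omega}\lambda\to\lambda$ and that $f\colon\omega\to Y$ is onto. Then $f\circ z$ follows $F$ for comeagerly many $z$, and hence for some $z\in Z$. Taking $Y$ to be a countable ordinal gives $\Dict(\omega_1,\omega_1)$, and then $\Dict(\omega_2,\omega_2)$ follows from Proposition~\ref{stepup} and the last claim. If $0^\#$ does not exist and $\lambda$ is uncountable, then Lemma~\ref{strong} gives a constructible set of size $\aleph_1$ that is closed under $F$. This set has a filtration in $L[A]$, so we can find $Y$ and $f$ in $L[A]$. Thus $L[A]$ is $\omega$-Baire.
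\end{proof}

\subsection{Dictionaries on Higher Cardinals}
The preceding argument dealt with the marks one at a time, which was possible because only countably many dense sets had to be met. For longer sequences we will handle all marks at once by restricting the ordering. The heart of the matter is Claim~\ref{programs}.

\begin{lemma}\label{main}
Let $\theta$ be regular and uncountable, and assume $\Dict(\theta,\theta)$ and $\App(\theta^+)$. Then there is a ${<}\theta$-distributive poset of size $\theta^+$ that preserves cofinalities and forces both $\Dict(\theta,\theta)$ and $\Dict(\theta^+,\theta^+)$.
\end{lemma}

\begin{proof}
Let $\W$ and $\vec a$ witness the hypotheses. An \emph{instruction} is a tuple of one of the forms
\[
(\mathsf{write},h,j),\qquad(\mathsf{insert},h,j),\qquad(\mathsf{below},h,j),\qquad(\mathsf{run},w),
\]
where $h,j<\theta$ and $w\in\W$. List all instructions with repetitions as $\vec I=\seq{I_\iota}{\iota<\theta}$, in such a way that $I_\iota$ satisfies $j<\iota$ in the first three cases and $\range(w)\subseteq\iota$ in the last. Fix a $\theta$-chain $\vec M$ with $\W,\vec a,\vec I\in M_0$.

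Let $S$ be the stationary set of approachable $\delta$ of cofinality $\theta$ such that $M_\delta\cap\theta^+=\delta$. For $\delta\in S$, let $e_\delta$ be the $<_\chi$-least surjection from $\theta$ onto $M_\delta$ such that $e_\delta\rest i\in M_\delta$ for all $i<\theta$. To see that there is one, let $\seq{\gamma_i}{i<\theta}$ enumerate a witness to approachability, and send the code of $(i,j)$ to the $j$th value of the $<_\chi$-least surjection from $\theta$ onto $M_{\gamma_i}$.

In this proof, a \emph{precondition} is a partial function $p$ on $S$ of size less than $\theta$ such that $p(\delta)\in{}^{<\theta}\delta$ for each of its \emph{marks} $\delta\in\dom(p)$. A \emph{condition} is a precondition $p\in M$ such that $p\rest\delta$ and $p(\delta)$ belong to $M_\delta$ for every mark $\delta$. We say that $q$ \emph{end-extends} $p$ if $p=q\rest\gamma$ for some $\gamma$.

By recursion on $\iota<\theta$ we define $p\cdot\iota$ for all preconditions $p$. For a word $u$, let $p\cdot u$ be the result of applying its letters in order, with coordinatewise unions at limits. In the first three clauses, $\delta$ is the $h$th mark of $p$ in increasing order, if there is one.
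\begin{enumerate}
\item Let $I_\iota=(\mathsf{write},h,j)$. If $\delta$ exists and $p(\delta)\sqsubseteq e_\delta(j)\in{}^{<\theta}\theta^+$, then replace $p(\delta)$ by $e_\delta(j)$. Otherwise $p\cdot\iota=p$.
\item Let $I_\iota=(\mathsf{insert},h,j)$. If $\delta$ exists and $e_\delta(j)$ is a condition that end-extends $p\rest\delta$, then replace $p\rest\delta$ by $e_\delta(j)$. Otherwise $p\cdot\iota=p$.
\item Let $I_\iota=(\mathsf{below},h,j)$. If $\delta$ exists, then replace $p\rest\delta$ by $(p\rest\delta)\cdot j$. Otherwise $p\cdot\iota=p\cdot j$.
\item Let $I_\iota=(\mathsf{run},w)$. Then $p\cdot\iota=p\cdot w$.
\end{enumerate}
By induction, $p\cdot\iota$ is a precondition that extends $p$ coordinatewise, and each of its new marks lies below a mark of $p$.

\begin{claim}\label{programs}
If $p$ is a condition, then so is $p\cdot\iota$ for every $\iota<\theta$.
\end{claim}

\begin{proof}
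We first show by induction on $\iota$ that if $\delta$ is a mark of a precondition $p$, then
\begin{equation}\label{local}
(p\cdot\iota)\rest(\delta+1)=(p\rest(\delta+1))\cdot\iota.
\end{equation}
For $\mathsf{run}$ this is immediate from the inductive hypothesis. For the other instructions it is clear if the $h$th mark of $p$ is at most $\delta$. If that mark is larger than $\delta$ or does not exist, then both sides equal $p\rest(\delta+1)$ for $\mathsf{write}$ and $\mathsf{insert}$, and both sides equal $(p\rest(\delta+1))\cdot j$ for $\mathsf{below}$.

Next let $p$ be a condition, let $\delta$ be a mark of $p$, and let $u\in\W$. We show that
\begin{equation}\label{inside}
(p\cdot u)\rest\delta\in M_\delta\quad\text{and}\quad(p\cdot u)(\delta)\in M_\delta.
\end{equation}
By \eqref{local} we may assume that $\delta$ is the largest mark. Choose $i<\theta$ with $\range(u)\subseteq i$, choose $\gamma<\delta$ such that $p\rest\delta$ and $e_\delta\rest i$ are in $M_\gamma$, and let $\gamma^*=M_\gamma\cap\theta^+<\delta$. Only instructions with indices below $i$ are ever called in the computation of $p\cdot u$. So the top mark enters this computation only through its position and through $e_\delta\rest i$, and all other marks that occur are below $\gamma^*$. Hence both objects in \eqref{inside} are definable in $(H(\chi),\in,<_\chi)$ from
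\[
u,\quad\vec I,\quad\vec a,\quad p\rest\delta,\quad p(\delta),\quad e_\delta\rest i,\quad\vec M\rest\gamma^*.
\]
All of these parameters are in $M_\delta$, which proves \eqref{inside}. Similarly, $p\cdot u\in M$.

Now we prove the claim by induction on $\iota$. The old marks are covered by \eqref{inside}, so we consider new ones. There are none for $\mathsf{write}$. For $\mathsf{insert}$ they are marks of the condition $e_\delta(j)$, and for $\mathsf{below}$ they are marks of $(p\rest\delta)\cdot j$, which is a condition by the inductive hypothesis. In both cases $p\cdot\iota$ end-extends that condition. For $(\mathsf{run},w)$ we show by induction on $\xi$ that $p\cdot(w\rest\xi)$ is a condition. Successor steps follow from the inductive hypothesis on $\iota$. If $\xi$ is a limit, then any given mark is already a mark of some $p\cdot(w\rest\zeta)$ with $\zeta<\xi$, and we apply \eqref{inside} to this condition and the segment of $w$ between $\zeta$ and $\xi$.
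\end{proof}

Let $\P$ be the set of conditions. Let $\le$ be the least preorder such that $q\le p$ whenever $q$ end-extends $p$ or $q=p\cdot\iota$ for some $\iota$. Call $N\prec H(\chi')$ \emph{suitable} if it has size $\theta$, includes $\theta$, contains the objects just defined, and satisfies $N\cap\theta^+\in S$. Since $S$ is stationary, any $\theta$ elements of $H(\chi')$ lie in a suitable model.

\begin{claim}\label{lifting}
Let $N$ be suitable, let $\delta=N\cap\theta^+$ be a mark of $q\in\P$, and let $D\in N$ be dense. Then there is some $\iota$ such that $q\cdot\iota$ agrees with $q$ from $\delta$ on and $(q\cdot\iota)\rest\delta\in D\cap N$.
\end{claim}

\begin{proof}
We have $q\rest\delta\in N$. By elementarity there are $r_0,\dots,r_n\in N\cap\P\subseteq M_\delta$ such that $r_0=q\rest\delta$, $r_n\in D$, and each $r_{k+1}$ either end-extends $r_k$ or has the form $r_k\cdot j$. Let $q_k=r_k\cup q\rest[\delta,\theta^+)$ and $h=\otp(\dom(r_k))$. In the first case, choose $j$ with $e_\delta(j)=r_{k+1}$. Then $(\mathsf{insert},h,j)$ takes $q_k$ to $q_{k+1}$. In the second case, $(\mathsf{below},h,j)$ does. Since $\W$ contains all finite words, one $\mathsf{run}$ instruction takes $q$ to $q_n$.
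\end{proof}

Let $p\in\P$ and let $\D$ be a family of at most $\theta$ dense open sets. Take a suitable $N$ with $\{p\}\cup\D\subseteq N$, let $\delta=N\cap\theta^+$, and let $p^*=p\cup\{(\delta,\emptyset)\}$. Put $p_u=p^*\cdot u$ for $u\in\W$. Clause (a) of Definition~\ref{Wclosed} holds because we can run any final segment of a word in $\W$, and clause (b) holds by Claim~\ref{lifting}. So $\P$ is $\W$-closed. By Proposition~\ref{distributive}, it is ${<}\theta$-distributive and preserves $\Dict(\theta,\theta)$. Claim~\ref{lifting} also shows that $p^*$ forces every name in $N$ for an ordinal to have its value in $N$, so $\theta^+$ remains regular. As $|\P|=\theta^+$, all cofinalities are preserved.

Finally, let $c_\delta$ be the union of the words that the generic filter places at $\delta$. Given $p$ and a name $\dot F$ for a function from ${}^{<\theta}\theta^+$ to $\theta^+$, take $N$, $\delta$, and $p^*$ as above with $\dot F\in N$. Below any $q\le p^*$, a $\mathsf{write}$ instruction lengthens the word $u$ at $\delta$ beyond any given ordinal less than $\theta$. Since $u\in N$, Claim~\ref{lifting} lets us decide $\dot F(u)$ to be some $\beta<\delta$ without changing $u$. Another $\mathsf{write}$ instruction replaces $u$ by $u\cat\langle\beta\rangle$. So $p^*$ forces that $c_\delta$ follows $\dot F$. The words $c_\delta$ therefore form a $(\theta,\theta^+)$-Baire family in the extension, and Proposition~\ref{stepup} supplies the shorter words needed for $\Dict(\theta^+,\theta^+)$.
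\end{proof}

We can now treat the cardinals below $\aleph_\omega$.

\begin{theorem}\label{finite}
Let $n<\omega$ and assume $\App(\omega_k)$ whenever $3\le k\le n$. Then there is a forcing that collapses $\aleph_{n+1}$ and preserves all other cardinals. More generally, if $n<m<\omega$ and $X\subseteq\{\aleph_k:0<k<n\}$, then there is a forcing that collapses exactly the cardinals in $X\cup\{\aleph_{n+1},\dots,\aleph_m\}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{firststep}, and then apply Lemma~\ref{main} with $\theta=\omega_2,\dots,\omega_{n-1}$ in turn. The forcing that precedes the step for $\theta$ is $\theta^+$-cc and preserves cofinalities, so it preserves $\App(\theta^+)$. Also, a ${<}\theta$-distributive forcing preserves $\Dict(\kappa,\lambda)$ for $\lambda<\theta$, because it adds no new functions from the dictionary to $\lambda$. We arrive at an extension with the same cofinalities in which $\Dict(\omega_k,\omega_k)$ holds for all $k\le n$, the case $k=0$ being trivial. By Proposition~\ref{stepup}, $\Dict(\omega_k,\omega_l)$ holds there whenever $k\le n$ and $k\le l<\omega$.

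The set to be collapsed is a finite union of maximal intervals $(\aleph_k,\aleph_l]$ with $k\le n$. Collapse these intervals from the top down using Proposition~\ref{collapse}. Each step preserves the dictionaries needed for the later ones.
\end{proof}

\subsection{All Patterns of Collapses}
Throughout this subsection we assume that $0^\#$ does not exist. Covering will carry us past the singular cardinals.

\begin{definition}\label{feasible}
A class of cardinals $C$ is \emph{feasible} if:
\begin{enumerate}
\item $C$ is closed and contains $\aleph_0$ and all sufficiently large cardinals;
\item whenever $\kappa<\lambda$ are consecutive elements of $C$ and $\lambda\ne\kappa^+$, both $\kappa$ and $\lambda$ are regular, and $\lambda$ is not the successor of a cardinal of cofinality less than $\kappa$.
\end{enumerate}
\end{definition}

For $\kappa\in C$, let $\kappa'$ be the next element of $C$. Then $\kappa'$ is always regular, and $\kappa'=\kappa^+$ if $\kappa$ is singular.

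Until Theorem~\ref{patterns}, fix a feasible $C$ with $\omega_1\in C$, and assume that $A\subseteq\omega_2$ is such that $L[A]$ is $\omega$-Baire and $\omega_1$-Baire. Let $\kappa_0=\omega_2$ if $\omega_2\in C$, and let $\kappa_0=\omega_1$ otherwise. Fix a regular $\Omega>\omega_2$ such that all cardinals from $\Omega$ on are in $C$, and let $R$ be the set of regular cardinals in $C\cap[\kappa_0,\Omega]$. Note that $\kappa'>\omega_2$ for all $\kappa\in R$.

We will iterate L{\'e}vy collapses taken from inner models. The class $C$ may code many reals, so we reveal it to these models gradually. To retain closure, we require all coordinates of a condition to have a common definition.

\begin{definition}
A \emph{term} is a tuple $\tau=(s,\varphi,\eta,\vec\beta)$, where the \emph{support} $s$ is a constructible set of ordinals that is bounded below every inaccessible cardinal of $L$, $\varphi$ is a formula, $\eta$ is an ordinal, and $\vec\beta\in{}^{<\omega}\eta$. For a set of ordinals $B$, let $\tau[B]$ be the set defined by $\varphi$ from $\vec\beta$ over $(L_\eta[B],\in,B\cap\eta)$. Fix an enumeration $\seq{\tau_x}{x\in\mathrm{Ord}}$ of the terms that is definable in $L$.
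\end{definition}

\begin{definition}
We define $\P_\alpha$ by recursion on $\alpha\in C\cap[\kappa_0,\Omega]$. Its conditions are all terms, and it adds a sequence $\seq{g_\kappa}{\kappa\in R\cap\alpha}$. In the extension by $\P_\kappa$, where $\kappa\in R$, we use the following notation:
\begin{enumerate}
\item $B_\kappa$ is a set of ordinals that canonically codes $A$, $\kappa$, $\kappa'$, $C\cap\kappa$, $R\cap\kappa$, and $\seq{g_\nu}{\nu\in R\cap\kappa}$;
\item $K_\kappa=L[B_\kappa]$ and $\Q_\kappa=\Col(\kappa,{<}\kappa')^{K_\kappa}$;
\item $\tau(\kappa)=\tau[B_\kappa]$ if $\kappa$ is in the support of $\tau$ and $\tau[B_\kappa]\in\Q_\kappa$, and $\tau(\kappa)=\emptyset$ otherwise.
\end{enumerate}
We let $\rho\le\tau$ in $\P_\alpha$ if $\rho\Vdash_{\P_\kappa}\rho(\kappa)\supseteq\tau(\kappa)$ for all $\kappa\in R\cap\alpha$. The function $g_\kappa$ is the union of the $\tau(\kappa)$ for $\tau$ in the generic filter.
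\end{definition}

There is only a set of equivalence classes of conditions, and we represent each by its first term. The recursion is absolute to $L[A,C\cap\alpha,R\cap\alpha]$, so $\P_\alpha$ belongs to this model.

Suppose that one formula with ordinal parameters defines in each $K_\kappa$, from $B_\kappa$, an element of $\Q_\kappa$. By reflection there is a term, with any prescribed support, whose values on its support are forced to be these elements. In particular, there is a term $[\rho,\tau]_\kappa$ that agrees with $\rho$ below $\kappa$ and with $\tau$ from $\kappa$ on. It follows as usual that $\P_\alpha$ is equivalent to $\P_\kappa*\dot\P_{\kappa,\alpha}$, where $\tau'\le\tau$ in $\P_{\kappa,\alpha}$ if $[\rho,\tau']_\kappa\le[\rho,\tau]_\kappa$ for some $\rho$ in the $\P_\kappa$-generic filter $G_\kappa$. Every element of $K_\kappa$ has the form $\tau[B_\kappa]$, so $\P_{\kappa,\kappa'}$ is equivalent to $\Q_\kappa$.

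\begin{lemma}\label{iteration}
For every $\alpha\in R$:
\begin{enumerate}[(a)]
\item $\P_\alpha$ has a dense subset of size at most $\alpha$;
\item $\P_\alpha$ forces that $\alpha$ is regular and that $C\cap\alpha$ is the set of cardinals below $\alpha$;
\item $\P_\alpha$ forces that $K_\alpha$ is $\sigma$-Baire for all regular $\sigma<\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\alpha$. The case $\alpha=\kappa_0$ holds by the choice of $A$. Assume that $\alpha>\kappa_0$ and that the lemma holds below $\alpha$.

\begin{claim}\label{tail}
If $\kappa\in R\cap\alpha$, then $\P_{\kappa,\alpha}$ is ${<}\kappa$-distributive in $V[G_\kappa]$, and it forces that $K_\kappa$ is still $\sigma$-Baire for all regular $\sigma<\kappa$.
\end{claim}

\begin{proof}
Work in $V[G_\kappa]$. Let $\lambda\ge\kappa$ be any cardinal so large that every condition in $\P_\alpha$ is equivalent to some $\tau_x$ with $x<\lambda$. By (c), $\W=K_\kappa\cap{}^{<\kappa}\lambda$ is a $(\kappa,\lambda)$-dictionary. By Proposition~\ref{distributive}, it suffices to show that $\P_{\kappa,\alpha}$ is $\W$-closed.

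Fix a condition $p$ and a word $u\in\W$. For $\nu\in R\cap[\kappa,\alpha)$, define in $K_\nu$ a sequence $\seq{q_\xi}{\xi\le\lh(u)}$ of elements of $\Q_\nu$ as follows. Let $q_0=p(\nu)$. Let $q_{\xi+1}=\tau_{u(\xi)}(\nu)$ if this extends $q_\xi$, and let $q_{\xi+1}=q_\xi$ otherwise. At limits take unions, which are conditions because $\nu$ is regular in $K_\nu$.

We want a term $p_u$ whose value at each such $\nu$ is $q_{\lh(u)}$. The definition above is uniform in $\nu$ and needs only ordinal parameters, because $B_\kappa$ is computed from $B_\nu$ and $\kappa$, and $u$ is determined by its position in the canonical well-order of $L[B_\kappa]$. It remains to find a support. Cover the letters of $u$ and the index of $p$ by a set $Y\in L$ of size at most $\kappa$, so that $\otp(Y)<\kappa'$. Let $s$ consist of $\kappa$ and all ordinals from $\kappa'$ on that lie in the support of some $\tau_y$ with $y\in Y$. Then $s\in L$, and $s$ is bounded below every inaccessible cardinal of $L$. For $\nu\notin s$ all of the $q_\xi$ are empty. So $p_u$ exists.

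Clearly $u\sqsubseteq v$ implies $p_v\le p_u\le p$. Suppose that $\tau_x\le p_u$, and let $v=u\cat\langle x\rangle$. Choose $\rho\in G_\kappa$ that witnesses $\tau_x\le p_u$ and forces that $p_v$ is obtained from $p_u$ by one more step of the construction, using the letter $x$. If $[\rho,p_v]_\kappa$ and $[\rho,\tau_x]_\kappa$ are equivalent in $\P_\nu$, then both force $\tau_x(\nu)\supseteq p_u(\nu)$, and so both force $p_v(\nu)=\tau_x(\nu)$. By induction on $\nu$ they are equivalent in $\P_\alpha$. Hence every extension of $p_u$ is equivalent to some $p_{u\cat\langle x\rangle}$, which gives clause (b) of Definition~\ref{Wclosed}.
\end{proof}

\emph{Case 1:} $\alpha=\kappa'$ for some $\kappa\in R$.

We first check that $K_\kappa$ satisfies $\nu^{<\kappa}<\kappa'$ for all $\nu<\kappa'$. This model has the form $L[B]$ for a subset $B$ of the regular cardinal $\kappa^*=\max\{\kappa,\omega_2^V\}<\kappa'$. So it satisfies $2^{<\kappa^*}=\kappa^*$ and $\GCH$ from $\kappa^*$ on. The inequality can therefore fail only if, in $K_\kappa$, we have $\kappa'=\nu^+$ for a singular $\nu$ of cofinality less than $\kappa$. Then $\square_\nu$ holds in $K_\kappa$ by Fact~\ref{covering}, so $\cf(|\nu|)<\kappa$ in $V[G_\kappa]$ by Fact~\ref{shelah}. But $\P_\kappa$ preserves all cardinals and cofinalities from $\kappa$ on. Hence in $V$, the cardinal $\kappa'$ is the successor of a cardinal of cofinality less than $\kappa$. This contradicts feasibility.

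It follows that $|\Q_\kappa|=\kappa'$, and that for each $\beta<\kappa'$ fewer than $\kappa'$ conditions are supported below $\beta$. Pressing down on the points of cofinality $\kappa$ shows as usual that $\Q_\kappa$ is $\kappa'$-cc in $V[G_\kappa]$. Together with Claim~\ref{tail}, this gives (a), (b), and (c) for $\sigma<\kappa$.

For $\sigma=\kappa$, work in $V[G_\alpha]$, where $\kappa'=\kappa^+$. Let $F\colon{}^{<\kappa}\lambda\to\lambda$ and put $U=K_\kappa\cap{}^{<\kappa}\lambda$. Let $N$ be the union of an increasing $\in$-chain $\seq{N_i}{i<\kappa}$ of elementary submodels of $H(\chi)$ of size $\kappa$, with $\kappa+1\subseteq N_0$ and $F,U\in N_0$. By Lemma~\ref{strong}, $Y=N\cap\lambda$ is constructible. Suppose that $u\in U$ is a word over $Y$. Its range is contained in some $N_i$, and hence in some constructible set of ordinals $Y'\in N$ of size at most $\kappa$. As $\otp(Y')<\kappa'$, the set $U\cap{}^{<\kappa}Y'\in N$ has size at most $\kappa$. So $u\in N$ and $F(u)\in Y$.

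The restriction of $F$ to $U\cap{}^{<\kappa}Y$ has size at most $\kappa$. By the chain condition, it belongs to the extension of $V[G_\kappa]$ by the coordinates of $\Q_\kappa$ below some $\beta<\kappa'$, and we may take $\beta\ge\otp(Y)$. The collapsing function $c\colon\kappa\to\beta$ added at coordinate $\beta$ is generic over that extension for the tree $K_\kappa\cap{}^{<\kappa}\beta$. If $\pi\in L$ maps $\beta$ onto $Y$, then $\pi\circ c\in K_\alpha$ follows $F$ by density.

\emph{Case 2:} $\alpha$ is a limit point of $C$, or $\alpha=\mu^+$ for a singular $\mu\in C$.

Put $\mu=\alpha$ in the first situation. In both situations $R\cap\mu$ is unbounded in $\mu$ and $\P_\alpha=\P_\mu$. For each $\kappa\in R\cap\mu$, the poset $\P_\alpha$ factors as a forcing of density at most $\kappa$ followed by a ${<}\kappa$-distributive one. So the cofinality of $\alpha$ does not drop below $\mu$, which means that $\alpha$ stays regular. The rest of (b) and (c) follow from the inductive hypothesis and Claim~\ref{tail}.

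If $\alpha=\mu$, then $\alpha$ is inaccessible in $L$. All supports are bounded below it, and (a) follows. Suppose that $\mu$ is singular, and let $K=L[A,C\cap\mu,R\cap\mu]$. By covering, we can choose in $K$ a dense set $D_\kappa\subseteq\P_\kappa$ of size less than $\mu$ for each $\kappa\in R\cap\mu$. A condition $\tau\in\P_\mu$ is determined up to equivalence by
\[
\{(\kappa,d,y):\kappa\in R\cap\mu,\ d\in D_\kappa,\ y\in\kappa'\times\kappa\times\kappa',\ d\Vdash_{\P_\kappa}y\in\tau(\kappa)\}.
\]
This is an element of $K$ and a subset of a fixed set of size $\mu$ in $K$. Hence $|\P_\mu|\le(2^\mu)^K=(\mu^+)^K\le\alpha$.
\end{proof}

We now drop the standing assumptions about $C$ and $A$ and prove the characterization announced in the introduction.

\begin{theorem}\label{patterns}
Assume that $0^\#$ does not exist, and let $C$ be a class of cardinals. Then some poset forces that $C$ is the class of all cardinals if and only if $C$ is feasible.

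In particular, for all regular $\kappa<\lambda$ there is a forcing that collapses exactly the cardinals in $(\kappa,\lambda]$. A cardinal can be collapsed without collapsing any other cardinal if and only if it is the successor of a regular cardinal.
\end{theorem}

\begin{proof}
Suppose that $C$ is the class of cardinals of a set-generic extension $V[G]$. Clause (1) of Definition~\ref{feasible} is clear. Let $\kappa<\lambda$ be consecutive in $C$ with $\lambda\ne(\kappa^+)^V$. If $\kappa$ were singular in $V[G]$, then $\lambda=(\kappa^+)^L\le(\kappa^+)^V$ by Fact~\ref{covering}. So $\kappa$ and $\lambda$ are regular in $V[G]$ and hence in $V$. If $\lambda=(\mu^+)^V$ and $\mu$ is singular in $V$, then $\square_\mu$ holds in $V$. Fact~\ref{shelah} gives $\cf^{V[G]}(\mu)=\kappa$, and so $\cf^V(\mu)\ge\kappa$.

Conversely, let $C$ be feasible and let $\kappa_1$ be its least uncountable element. Force with the $\kappa_1$-cc poset $\Col(\omega,{<}\kappa_1)$, and then apply Lemma~\ref{firststep}. In the resulting model $C$ is still feasible, $\omega_1\in C$, and there is a set $A$ as required above. By Lemma~\ref{iteration}, the poset $\P_\Omega$ forces that the cardinals below $\Omega$ are those in $C$, and it preserves all cardinals from $\Omega$ on. The last two assertions follow by inspecting Definition~\ref{feasible}.
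\end{proof}

\subsection{Remaining Questions}

The first case that our theorems leave undecided in $\ZFC$ is the following.

\begin{question}
Suppose that $0^\#$ exists and $\App(\omega_3)$ fails. Must there be a forcing that collapses $\aleph_4$ and no other cardinal?
\end{question}

By Theorem~\ref{finite}, it would be enough to force $\App(\omega_3)$ while preserving cardinals. A different difficulty appears where the singular cardinals hypothesis fails, since covering is then unavailable.

\begin{question}
Suppose that $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}>\aleph_{\omega+2}$. Must there be a forcing that collapses $\aleph_{\omega+2}$ and no other cardinal?
\end{question}

Finally, we have made no attempt to keep our extensions minimal in the sense of \cite{BCH,Levine}.

\begin{question}
Suppose that $0^\#$ does not exist, $\kappa$ is regular, and $2^{<\kappa}>\kappa^+$. Must there be a $|(\kappa^+)^V|=\kappa$-minimal extension in which all other cardinals are preserved?
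\end{question}

\end{document}
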